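\documentclass[10pt]{article}
\usepackage[a4paper,text={16cm,23cm}]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\sC}{\mathscr C}
\newcommand{\II}{\mathrm{II}}

\title{Ergodicity of stochastic approximations with chaotic mean dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

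\begin{document}
\maketitle

\begin{center}
\begin{minipage}{.85\textwidth}
\textbf{Abstract:} A Robbins--Monro algorithm is an inhomogeneous Markov chain whose generators converge to a vector field. If this field is chaotic, it has uncountably many invariant measures, and the theory of asymptotic pseudotrajectories does not say which of them describes the algorithm. We prove that, for every $\sC^\infty$ field, almost surely, the entropy of each limit of the occupation measures is at least the sum of the positive Lyapunov exponents measured along the run. For Axiom A fields without cycles, we deduce that the algorithm converges almost surely to an attractor and equidistributes according to its Sinai--Ruelle--Bowen measure. If the attractors are mixing, we show that it also converges in law. Equidistribution holds on the Lorenz attractor as well. The innovations may take finitely many values and have a degenerate covariance, and all the steps $n^{-a}$, $0<a\le1$, are covered.

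\tableofcontents
\end{minipage}
\end{center}

\section{Introduction}

Let $F$ be a smooth vector field on $\R^D$, and let $(\gamma_n)_{n\ge1}$ decrease to $0$ with an infinite sum. We study the recursion
\begin{equation}\label{eq:RM}
y_{n+1}=y_n+\gamma_{n+1}\big(F(y_n)+U_{n+1}\big),
\end{equation}
where the innovations $U_n$ are conditionally centered. Typically, $(y_n)$ is an inhomogeneous Markov chain whose rescaled generators converge to $\mathcal L=F\cdot\nabla$. We ask whether this chain is ergodic when the flow of $F$ is chaotic, and what its limit is.

Benaïm, Bouguet and Cloez \cite{BBC17} showed that a chain with converging generators inherits the ergodicity of the limit process. They require the limit semigroup to drive the laws of the chain to one measure, uniformly. Later work has sharpened the rates in similarly stable situations (see e.g. \cite{PP23}). For $\mathcal L=F\cdot\nabla$, such a hypothesis essentially asks for an attracting equilibrium. Indeed, however chaotic a flow may be, it preserves the atoms of a law, and it has many invariant measures. If the chain is ergodic, this must come from its noise, which is absent from the limit.

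The pathwise theory meets the same obstacle. The limit set of a bounded run is internally chain transitive \cite{BH96,Ben99}, and the limits of its occupation measures are invariant \cite{BS00}. The noise is known to exclude linearly unstable equilibria \cite{Pem90,BD96}, unstable periodic orbits \cite{BH95} and subsets of normally repelling manifolds \cite[Section~9]{Ben99}. This settles the case of Morse--Smale fields \cite{BH95}. It does not exclude a general horseshoe, and it does not choose among the invariant measures of a strange attractor. For steps of order $1/n$, a run can sometimes be shadowed by a true orbit \cite[Section~8]{Ben99}. For $\gamma_n=n^{-a}$ with $a<1$, the exponential rate $\lambda(\gamma,\gamma)$ of \cite{Ben99,BBC17} vanishes, and these shadowing theorems do not apply.

We prove that the noise selects the Sinai--Ruelle--Bowen (SRB) measures. Our first theorem is an entropy inequality which holds for every $\sC^\infty$ field, with no hyperbolicity. It identifies the almost sure behavior of \eqref{eq:RM} for Axiom A fields without cycles, and on Lorenz attractors. Our second theorem gives convergence in law on mixing hyperbolic attractors. Together, they yield convergence in law and functional convergence, the qualitative conclusions of \cite{BBC17}, in a setting where the ergodicity assumption of that paper fails.

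The closest earlier results concern zero-noise limits of \emph{stationary} perturbations. Kifer \cite{Kif88} and Young \cite{You86} proved that these limits are SRB measures on hyperbolic attractors, and Kifer also treated geometric Lorenz models. Cowieson and Young \cite{CY05} obtained entropy inequalities for zero-noise limits of random $\sC^\infty$ maps. These works rely on transition densities. For deterministic orbits started from a Lebesgue-typical point, analogues of our inequality are due to Catsigeras, Cerminara and Enrich \cite{CCE15}, under domination, and to Burguet \cite{Bur20}, for $\sC^\infty$ maps. In \eqref{eq:RM} there is no stationary measure and no density: for an urn, or an algorithm sampling from a finite data set, $y_n$ takes finitely many values. Nor does one step need to be a smooth random map. We know of no published identification of the limit of such a chain on a chaotic attractor.

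Here is the main idea. We observe the chain at intervals of length $L$ and blur each observation at the scale $\sqrt{\gamma_n}$ of the noise. The blurred path has a density, and we compare it with the density of a composition of smooth maps. The comparison loses a constant factor on each interval, but this factor \emph{does not depend on $L$}, so it disappears from all exponential rates as $L\to\infty$. The other tools are borrowed. The Gaussian approximation on an interval uses Lindeberg's method, as does \cite{BBC17}. Volumes are bounded with Yomdin's theory \cite{Yom87,Gro87}, in the integrated form of Kozlovski \cite{Koz98}. For convergence in law, we use a coupling in the spirit of \cite{HMS11}, the iteration of unstable discs of \cite{PS82,Dol04}, and Margulis' thickening argument.

Section~\ref{sec:results} contains the assumptions and the theorems. Section~\ref{sec:illustrations} applies them to weighted urns, to the Lorenz equations and to finite populations. The theorems are proved in Section~\ref{sec:proofs}, up to three lemmas which are proved in Section~\ref{sec:appendix}.

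\section{Main results}\label{sec:results}

\subsection{Framework}

Throughout, $F$ is $\sC^\infty$ and generates a flow $(\phi_t)_{t\in\R}$, and $(y_n)$ is adapted to a filtration $(\cF_n)$. The Markov property is never needed. Our notation is as follows.
\begin{itemize}
\item $\tau_n=\gamma_1+\dots+\gamma_n$, $m(t)=\max\{n:\tau_n\le t\}$ and $Y_t=y_{m(t)}$.
\item $\nu_t=t^{-1}\int_0^t\delta_{Y_s}\,ds$ is the occupation measure. Thus $\nu_{\tau_n}=\tau_n^{-1}\sum_{k<n}\gamma_{k+1}\delta_{y_k}$.
\item For a $D\times D$ matrix $A$, $\|A\|_\wedge=\max_{0\le j\le D}\|\wedge^jA\|$ is the norm of the induced map on the exterior algebra. It is the product of the singular values larger than $1$, and it is submultiplicative.
\item $J_t$ solves $\dot J_t=DF(Y_t)J_t$ with $J_0=I$, and $\chi_t=t^{-1}\log\|J_t\|_\wedge$. This is the sum of the positive Lyapunov exponents measured along the run up to time $t$.
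\item $h(\nu)$ is the Kolmogorov--Sinai entropy of $\phi_1$ for an invariant probability measure $\nu$.
\item For a compact set $\Lambda$, $\Omega_\Lambda$ is the event $\{d(y_n,\Lambda)\to0\}$.
\end{itemize}

A \emph{dominated splitting} over a compact invariant set $\Lambda$ is a continuous invariant decomposition $\R^D=E_x\oplus G_x$, of constant dimensions, such that
\[\|D\phi_t|_{E_x}\|\,\|(D\phi_t|_{G_x})^{-1}\|\le Ce^{-ct}\qquad(x\in\Lambda,\ t\ge0)\]
for some $C,c>0$. Either bundle may be trivial. The growth rate of volume along $G$ is the continuous function $\psi_G(x)=\frac{d}{dt}\big|_{t=0}\log|\det(D\phi_t|_{G_x})|$.

A \emph{basic set} is either a hyperbolic equilibrium, or a compact, locally maximal, transitive invariant set without equilibria, with dense periodic orbits and a hyperbolic splitting $E^s\oplus\R F\oplus E^u$. It has a dominated splitting with $G=E^u$. A \emph{hyperbolic attractor} is a basic set which attracts one of its neighborhoods uniformly. It is \emph{mixing} if the flow is topologically mixing on it; a sink is mixing. We use the following classical results, which are trivial for equilibria.

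\begin{theorem}[Bowen and Ruelle {\cite[Sections 3--5]{BR75}}]\label{thm:BR}
Let $\Lambda$ be a basic set.
\begin{enumerate}[i)]
\item Every invariant probability measure $\nu$ on $\Lambda$ satisfies $h(\nu)\le\nu(\psi_{E^u})$. Equality holds for some $\nu$ if and only if $\Lambda$ is an attractor. It then holds for exactly one measure, the SRB measure $\pi_\Lambda$, whose support is $\Lambda$.
\item If $\Lambda$ is a mixing attractor and $\ell$ is an absolutely continuous probability measure supported in its basin, then $(\phi_t)_*\ell\to\pi_\Lambda$ weakly as $t\to\infty$.
\end{enumerate}
\end{theorem}

\subsection{Assumptions and main theorems}

The first assumption allows $\gamma_n=\gamma_1n^{-a}$ for every $0<a\le1$, as well as much slower sequences.

\begin{assumption}[Steps]\label{ass:steps}
The positive sequence $(\gamma_n)$ is non-increasing and tends to $0$, and $M_0:=\sup_n(\gamma_{n+1}^{-1}-\gamma_n^{-1})$ is finite.
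\end{assumption}

The second one is of the kind used for the central limit theorem at a stable equilibrium.

\begin{assumption}[Innovations]\label{ass:noise}
There exist $q\ge3$, $\alpha\in(0,1]$, a locally $\alpha$-Hölder map $\Sigma$ from $\R^D$ to the non-negative symmetric matrices, and a locally bounded function $M_1$ such that
\[\E[U_{n+1}|\cF_n]=0,\qquad\E[U_{n+1}U_{n+1}^\top|\cF_n]=\Sigma(y_n),\qquad\E[|U_{n+1}|^q|\cF_n]\le M_1(y_n).\]
Moreover, for all $x\in\R^D$ and $t>0$, the following matrix is invertible:
\[\Gamma_t(x)=\int_0^tD\phi_s(x)^{-1}\,\Sigma(\phi_s(x))\,\big(D\phi_s(x)^{-1}\big)^\top ds.\]
\end{assumption}

The last condition holds if $\Sigma$ is positive definite. It also holds for second order systems in which a non-degenerate noise acts on the velocity only.

\begin{theorem}[Entropy inequality]\label{thm:entropy}
Under Assumptions~\ref{ass:steps} and \ref{ass:noise}, the following holds almost surely on $\{\sup_n|y_n|<\infty\}$. Whenever $t_i\to\infty$ and $\nu_{t_i}$ converges weakly to some $\nu$, the measure $\nu$ is invariant and
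\[\limsup_{i\to\infty}\chi_{t_i}\le h(\nu).\]
\end{theorem}

\begin{theorem}[Convergence in law]\label{thm:law}
Under Assumptions~\ref{ass:steps} and \ref{ass:noise}, let $\Lambda$ be a mixing hyperbolic attractor. For every event $\Omega'\subseteq\Omega_\Lambda$ and every bounded continuous function $\varphi$,
\[\lim_{n\to\infty}\E[\varphi(y_n)\one_{\Omega'}]=\prob(\Omega')\,\pi_\Lambda(\varphi).\]
\end{theorem}

\begin{remark}[Exponents along the run]
In Theorem~\ref{thm:entropy}, $\chi_t$ cannot be replaced by the positive exponents of $\nu$. For an attracting figure eight in the plane, $\nu$ is the Dirac mass at the saddle, which has a positive exponent and no entropy. The theorem shows that $\chi_t\to0$ in this example, and more generally along bounded runs of every gradient flow and every planar flow.
\end{remark}

\subsection{Consequences}

To bound $\chi_t$ from below, we need the run to follow the flow on all late intervals of bounded length.

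\begin{assumption}[Summability]\label{ass:sum}
With $q$ as in Assumption~\ref{ass:noise}, $\sum_n\gamma_n^{1+q/2}<\infty$.
\end{assumption}

For bounded or Gaussian innovations, this is no restriction on $a\in(0,1]$. By \cite[Propositions~4.1 and 4.2, Theorem~5.7]{Ben99}, it implies that, almost surely on $\{\sup_n|y_n|<\infty\}$,
\begin{equation}\label{eq:APT}
\lim_{t\to\infty}\sup_{0\le s\le T}|Y_{t+s}-\phi_s(Y_t)|=0\qquad\text{for all }T>0,
\end{equation}
and the limit set of $(y_n)$ is internally chain transitive.

\begin{theorem}[Selection of invariant measures]\label{thm:dominated}
Under Assumptions~\ref{ass:steps}, \ref{ass:noise} and \ref{ass:sum}, let $\Lambda$ be a compact invariant set with a dominated splitting $E\oplus G$. Almost surely on $\Omega_\Lambda$, whenever $t_i\to\infty$ and $\nu_{t_i}\to\nu$,
\[\nu(\psi_G)\le\liminf_{i\to\infty}\chi_{t_i}\le\limsup_{i\to\infty}\chi_{t_i}\le h(\nu).\]
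\end{theorem}

In particular, $\prob(\Omega_\Lambda)=0$ if $h(\nu)<\nu(\psi_G)$ for every invariant $\nu$ on $\Lambda$. This single criterion excludes unstable equilibria, unstable periodic orbits and horseshoes. The first two cases are known under weaker assumptions on $F$ and on the covariance \cite{Pem90,BD96,BH95}.

\begin{assumption}[Hyperbolicity]\label{ass:hyp}
Almost surely, $(y_n)$ is bounded and lies in a closed set $\mathcal K$. There are disjoint basic sets $\Lambda_1,\dots,\Lambda_p$ such that every compact internally chain transitive subset of $\mathcal K$ lies in one of them.
\end{assumption}

The condition on the flow holds for dissipative Axiom A flows without cycles.

\begin{theorem}[Ergodicity]\label{thm:ergodicity}
Let Assumptions~\ref{ass:steps}, \ref{ass:noise}, \ref{ass:sum} and \ref{ass:hyp} hold.
\begin{enumerate}[i)]
\item Almost surely, there is a random index $I$ such that $\Lambda_I$ is an attractor, the limit set of $(y_n)$ is the whole of $\Lambda_I$, and
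\[\nu_t\longrightarrow\pi_{\Lambda_I},\qquad\chi_t\longrightarrow h(\pi_{\Lambda_I}).\]
\item If the attractors among the $\Lambda_i$ are mixing, then $y_n$ converges in law to $\pi=\sum_i\prob(I=i)\pi_{\Lambda_i}$, the sum being over the attractors. Moreover, as $t\to\infty$, $(Y_{t+s})_{s\ge0}$ converges in law in the Skorokhod space to the stationary process $(\phi_s(X))_{s\ge0}$, where $X$ has law $\pi$.
\end{enumerate}
\end{theorem}

\begin{remark}[Mixing and speed]
Some mixing is needed in \emph{ii)}. Near an attracting periodic orbit, the phase of the run differs from the deterministic phase by a martingale and a drift, both controlled by $\sum_n\gamma_n^2$. If this sum is small, the law keeps rotating. We make no assumption on the rate of mixing, and we obtain no rate of convergence.
\end{remark}

\section{Illustrations}\label{sec:illustrations}

\subsection{Weighted Urns}

Let $\Delta$ be the simplex with vertices $e_0,\dots,e_D$, and let $p$ be a $\sC^\infty$ map from $\Delta$ to its interior. Given the past, draw the color $\iota_{n+1}=i$ with probability $p_i(y_n)$, and set
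\[y_{n+1}=y_n+\gamma_{n+1}(e_{\iota_{n+1}}-y_n),\qquad\gamma_n=n^{-a},\quad0<a\le1.\]
This is a self-interacting version of the weighted random walk of \cite{BBC17}. Its mean field is $F(y)=p(y)-y$. On a compact subset of the interior of $\Delta$, a small multiple of any smooth field has this form, so strange attractors do occur.

\begin{proposition}[Results for weighted urns]
If $F$ satisfies Axiom A without cycles on $\Delta$, the conclusions of Theorem~\ref{thm:ergodicity} hold.
\end{proposition}

\begin{proof}
We work in the affine hull of $\Delta$. The innovations $e_{\iota_{n+1}}-p(y_n)$ are bounded and centered. Their covariance $\mathrm{diag}(p)-pp^\top$ is Lipschitz, and it is positive definite on the tangent space. Extend $F$ to a field with compact support, and extend $\Sigma$ by composing it with the projection onto $\Delta$. All the assumptions hold, with $\mathcal K=\Delta$ and $q$ large.
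\end{proof}

\subsection{Decreasing Step Euler Scheme for the Lorenz Equations}

A transitive attractor $\Lambda$ in $\R^3$ is \emph{singular hyperbolic} if its equilibria are hyperbolic and it has a dominated splitting in which $E$ is a uniformly contracted line and area in $G$ is uniformly expanded. Such an attractor carries a unique SRB measure $\pi$ \cite{APPV09,LY17}, that is, a unique invariant measure with a positive exponent and absolutely continuous conditional measures on unstable manifolds. The classical field
\[F(x)=\big(10(x_2-x_1),\ 28x_1-x_2-x_1x_3,\ x_1x_2-\tfrac83x_3\big)\]
has a singular hyperbolic attractor \cite{Tuc02}, and $(\phi_1,\pi)$ is then isomorphic to a Bernoulli shift \cite{LMP05,Rat78}.

\begin{proposition}[Results for Lorenz attractors]
Under Assumptions~\ref{ass:steps}, \ref{ass:noise} and \ref{ass:sum}, let $\Lambda$ be a singular hyperbolic attractor. Almost surely on $\Omega_\Lambda$, $\nu_t\to\pi$ and $\chi_t\to h(\pi)$, which is the positive exponent of $\pi$. If $(\phi_1,\pi)$ is Bernoulli, then moreover, for every bounded continuous $\varphi$,
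\[\lim_{T\to\infty}\frac1T\int_0^T\big|\E[\varphi(Y_t)\one_{\Omega_\Lambda}]-\prob(\Omega_\Lambda)\pi(\varphi)\big|^2dt=0.\]
\end{proposition}

Thus an Euler scheme perturbed by independent random signs computes the SRB averages and the Lyapunov exponent of the Lorenz attractor from a single run, whenever this run approaches the attractor. Conditions for $\prob(\Omega_\Lambda)>0$ are given in \cite[Section~7]{Ben99}. Convergence in law is obtained here only along a set of times of density one.

\begin{proof}
Let $\mu$ be an ergodic measure on $\Lambda$. If it sits on an equilibrium, then $h(\mu)=0<\mu(\psi_G)$. Otherwise the direction of the flow has exponent $0$, so the exponents in $G$ are $0$ and $\mu(\psi_G)>0$. Ruelle's inequality gives $h(\mu)\le\mu(\psi_G)$, and equality holds if and only if $\mu$ is an SRB measure \cite{LY85}. By ergodic decomposition, $\pi$ is the only invariant measure with $h(\nu)\ge\nu(\psi_G)$. The first claim now follows from Theorem~\ref{thm:dominated}.

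Let $Y'$ be an independent copy of $Y$. The pair $(Y,Y')$ satisfies our assumptions for the product field on $\R^6$, and its exponent is $\chi_t+\chi_t'$. When both copies approach $\Lambda$, Theorem~\ref{thm:entropy} shows that every limit of the occupation measures of the pair is an invariant measure with marginals $\pi$ and entropy at least $2h(\pi)$. Represent $(\phi_1,\pi)$ by a sequence of independent symbols from a finite alphabet. The pairs of symbols can have entropy $2h(\pi)$ only if they are independent and have independent components. Hence the limit is $\pi\otimes\pi$. If $\pi(\varphi)=0$, then $T^{-1}\int_0^T\varphi(Y_t)\varphi(Y'_t)\,dt\to0$ on this event, and we take expectations.
\end{proof}

\subsection{Constant Steps and Finite Populations}

Consider a population of size $1/\gamma$ with type frequencies $y\in\Delta$. At each step, one individual passes from type $i$ to type $j$ with probability $p_{ij}(y)$. If the $p_{ij}$ are smooth, are positive exactly when $y_i>0$, and have a sum smaller than $1$, this lattice chain satisfies Assumption~\ref{ass:noise} with the constant step $\gamma$. As $\gamma\to0$, the limit points of the stationary laws of such chains are invariant under the flow \cite{Ben98,FP99}. We can identify them on chaotic attractors.

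\begin{proposition}[Results for constant steps]
For each $\gamma$ in a sequence tending to $0$, let $\pi_\gamma$ be the law of a stationary solution of \eqref{eq:RM} with $\gamma_n\equiv\gamma$. Suppose that these solutions lie in one compact set and satisfy Assumption~\ref{ass:noise} with the same $\Sigma$, $q$ and $M_1$. If $\pi_\gamma\to\nu$ and $\Lambda$ is a mixing hyperbolic attractor, then $\nu(\,\cdot\cap\Lambda)=\nu(\Lambda)\pi_\Lambda$.
\end{proposition}

\begin{proof}
This is trivial for a sink. Otherwise we use Proposition~\ref{prop:relax} below, which only needs the steps to be small. Together with stationarity, it gives $\pi_\gamma(\varphi)\ge\pi_\gamma(O)\pi_\Lambda(\varphi)-2\varepsilon$ for bounded Lipschitz $\varphi\ge0$ and small $\gamma$, where $O$ is an open neighborhood of $\Lambda$. Hence $\nu\ge\nu(\Lambda)\pi_\Lambda$. Both sides give the same mass to $\Lambda$, so they agree there.
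\end{proof}

\section{Proofs of theorems}\label{sec:proofs}

We first localize. Let $B_R$ be the closed ball of radius $R$, and let $\theta$ be a smooth cutoff with compact support, equal to $1$ on $B_{R+1}$. Replace $F$ by $\theta F$ and $\Sigma$ by $\theta\Sigma+\min(1,d(\cdot,B_R))I$. After the first exit from $B_R$, continue \eqref{eq:RM} with the new field and with Gaussian innovations of the new covariance. Nothing changes on $\{\sup_n|y_n|\le R\}$, and $R$ is arbitrarily large. The matrices $\Gamma_1(x)$ are still invertible, are continuous in $x$, and equal $I$ outside a compact set. In Theorems~\ref{thm:entropy}, \ref{thm:law} and \ref{thm:dominated}, we may therefore assume that
\[F\in\sC_c^\infty,\qquad\Sigma\text{ is bounded and }\alpha\text{-Hölder},\qquad M_1\text{ is constant},\qquad\Gamma_1\ge cI.\]

Positive constants $c,C$ depend only on these data and on $D$ and $M_0$. Further dependence is shown by a subscript; \emph{in particular, $c$ and $C$ never depend on the parameter $L$ below}.

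Fix an integer $L\ge2$, and set $f=\phi_L$ and
\[x_k=Y_{kL},\quad\cG_k=\cF_{m(kL)},\quad\sigma_k=\gamma_{m(kL)+1}^{1/2},\quad Z_k=\frac{x_{k+1}-f(x_k)}{\sigma_k},\quad A_k=J_{(k+1)L}J_{kL}^{-1}.\]
Since $\gamma_n/\gamma_{n+1}\le e^{M_0\gamma_n}$, we have
\begin{equation}\label{eq:steps}
\gamma_{n+1}\ge\gamma_{j+1}e^{-M_0(\tau_n-\tau_j)}\qquad(n\ge j).
\end{equation}
Thus $c_L\sigma_k\le\sigma_{k+1}\le\sigma_k$ when $\sigma_k\le1$. We write $W_1$ for the Wasserstein distance. The proofs of the next two lemmas are in Section~\ref{sec:appendix}.

\begin{lemma}[Gaussian approximation on a window]\label{lem:window}
There are deterministic symmetric matrices $V_k(x)$ such that the following holds whenever $\sigma_k\le c_L$.
\begin{enumerate}[i)]
\item $\E[|Y_{kL+s}-\phi_s(x_k)|\,|\,\cG_k]\le C_L\sigma_k$ for $0\le s\le L$, and $\E[\|A_k-Df(x_k)\|\,|\,\cG_k]\le C_L\sigma_k$.
\item The conditional law of $Z_k$ given $\cG_k$ is within $W_1$-distance $C_L\sigma_k^{\alpha/3}$ of $\mathscr N(0,V_k(x_k))$.
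\item $V_k$ is bounded and $\alpha$-Hölder with constant $C_L$, and
\[V_k(x)\ge c\,Df(x)Df(x)^\top,\qquad V_k(x)\ge c\,(\sigma_{k+1}/\sigma_k)^2I.\]
\end{enumerate}
\end{lemma}

\begin{lemma}[Volume in a tube]\label{lem:tube}
Let $r\ge2$, $M\ge1$ and $0<\rho\le1$. Let $g_0,\dots,g_{n-1}$ be $\sC^r$ maps of $\R^D$ with $\rho^{i-1}\|D^ig_k\|_\infty\le M$ for $1\le i\le r$, and put $g^k=g_{k-1}\circ\dots\circ g_0$. For any points $a_0,\dots,a_n$,
\[\int\one\{|g^k(x)-a_k|\le\rho\text{ for }0\le k\le n\}\,\|Dg^n(x)\|_\wedge\,dx\le C\big(C_rM^{D/r}\big)^n.\]
\end{lemma}

We shall also use the strong law for martingales: if $\zeta_k$ is $\cH_{k+1}$-measurable for a filtration $(\cH_k)$ and $\sup_k\E\zeta_k^2<\infty$, then $n^{-1}\sum_{k<n}(\zeta_k-\E[\zeta_k|\cH_k])\to0$ almost surely.

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
Fix integers $r,L\ge2$, and put $M=1+\|Df\|_\infty\le2e^{L\|DF\|_\infty}$. We shall choose, in this order, a constant $K$, a radius $\rho\le1$ and a deterministic index $k_0$. All the indices $k$ below are at least $k_0$, which is taken large enough for each estimate to hold.

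\emph{Step 1: blurring.} Let $(\eta_k)$ be independent of each other and of $\cF_\infty$, with a fixed Lipschitz density $\vartheta$ supported in the unit ball. Set
\[X_k=x_k+\sigma_k\eta_k,\qquad\cH_k=\cG_k\vee\sigma(\eta_j:j\le k).\]
By Lemma~\ref{lem:window}.i), we can choose $K=K_L$ so that
\[\kappa_k:=1+\frac{\|A_k-Df(X_k)\|}{K\sigma_k}\qquad\text{satisfies}\qquad\E[\kappa_k|\cH_k]\le2.\]
Partition $\R^D$ by a grid of cubes of diameter $\rho/2$. We identify a cube with its center, and write $a_k$ for the cube containing $x_k$. Then $|X_k-a_k|\le\rho$. Define the norms
\[|v|_{k,a}=\sigma_k^{-1}|V_k(a)^{-1/2}v|.\]
Since $V_k\ge c_LI$ and $V_k$ is uniformly Hölder, we can choose $\rho$ so small that:
\begin{enumerate}[(a)]
\item $\frac12V_k(a)\le V_k(x)\le2V_k(a)$ for $x$ in the cube $a$;
\item $|K\sigma_k\Theta v|_{k,a}\le1$ for $|v|\le\rho$ and every matrix $\Theta$ with entries $\pm1$;
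\item $\rho^{i-1}\|D^if\|_\infty\le M$ for $2\le i\le r$.
\end{enumerate}

Given $\cH_k$, the variable $X_{k+1}$ has the density
\[u\longmapsto\sigma_{k+1}^{-D}\,\E\Big[\vartheta\Big(\frac{u-f(x_k)-\sigma_kZ_k}{\sigma_{k+1}}\Big)\Big|\cG_k\Big].\]
By Lemma~\ref{lem:window}.ii), replacing $Z_k$ with a Gaussian vector changes this by at most $C_L\sigma_k^{\alpha/3-D}$. After the replacement it is at most $(2\pi)^{-D/2}\sigma_k^{-D}\det V_k(x_k)^{-1/2}$. Using (a) and $V_k\le C_LI$, we conclude that the conditional density of $X_{k+1}$ is bounded by $b_k(a_k)$, where
\begin{equation}\label{eq:density}
b_k(a)=2^{D/2}\sigma_k^{-D}\det V_k(a)^{-1/2}.
\end{equation}

Next, let $\omega_k=1+|X_{k+1}-f(X_k)|_{k,a_k}$. We have
\[X_{k+1}-f(X_k)=\sigma_kZ_k+\sigma_{k+1}\eta_{k+1}-\sigma_kDf(x_k)\eta_k+O_L(\sigma_k^2).\]
By (a) and Lemma~\ref{lem:window}.ii), the norm of the first term has conditional mean at most $\sqrt{2D}+1$. By (a) and the two lower bounds in Lemma~\ref{lem:window}.iii), the norms of the second and third terms are at most $\sqrt{2/c}$. The norm of the last term tends to $0$. Thus $\E[\omega_k|\cH_k]\le C$, with $C$ independent of $L$. The variables $\log\kappa_k$ and $\log\omega_k$ are then bounded in $L^2$, and Jensen's inequality and the strong law give
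\begin{equation}\label{eq:weights}
\limsup_{n\to\infty}\frac1n\sum_{k=k_0}^{n-1}\log\big(\kappa_k^{D^2}\omega_k^{D+1}\big)\le C\qquad\text{a.s.}
\end{equation}

\emph{Step 2: one itinerary.} Set
\[T_n=\|A_{n-1}\cdots A_{k_0}\|_\wedge\prod_{k=k_0}^{n-1}\kappa_k^{-D^2}\omega_k^{-D-1}.\]
For a deterministic sequence of cubes $\mathbf w=(w_{k_0},\dots,w_n)$, let $\Omega_{\mathbf w}=\{a_k=w_k\text{ for }k_0\le k\le n\}$. We claim that
\begin{equation}\label{eq:key}
\E[\one_{\Omega_{\mathbf w}}T_n]\le C\sigma_{k_0}^{-D}B^{n},\qquad B=C_rM^{D/r}\ge1.
\end{equation}

We first deal with the difference between $A_k$ and $Df(X_k)$. An affine function $\zeta$ from $\R$ to a normed space satisfies $\|\zeta(t)\|\le\max(1,|t|)\max_\pm\|\zeta(\pm1)\|$. The map induced by a product of matrices on the exterior algebra is affine in each entry of each factor, and the entries of $(A_k-Df(X_k))/(K\sigma_k)$ are at most $\kappa_k$ in absolute value. Treating the entries one at a time, we obtain
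\[\|A_{n-1}\cdots A_{k_0}\|_\wedge\prod_k\kappa_k^{-D^2}\le\sum_{\Theta}\Big\|\big(Df(X_{n-1})+K\sigma_{n-1}\Theta_{n-1}\big)\cdots\big(Df(X_{k_0})+K\sigma_{k_0}\Theta_{k_0}\big)\Big\|_\wedge.\]
The sum runs over the $2^{D^2(n-k_0)}$ sequences of matrices $\Theta_k$ with entries $\pm1$.

Fix such a sequence, and put $g_k(x)=f(x)+K\sigma_k\Theta_k(x-w_k)$. On $\Omega_{\mathbf w}$, (b) gives $2\omega_k\ge1+|X_{k+1}-g_k(X_k)|_{k,w_k}$. The contribution of $\Theta$ to $T_n$ is therefore at most $\Psi(X_{k_0},\dots,X_n)$, where
\[\Psi(u)=\one\{|u_k-w_k|\le\rho\text{ for all }k\}\,\|Dg_{n-1}(u_{n-1})\cdots Dg_{k_0}(u_{k_0})\|_\wedge\prod_{k=k_0}^{n-1}\frac{2^{D+1}}{(1+|u_{k+1}-g_k(u_k)|_{k,w_k})^{D+1}}.\]
Condition successively on $\cH_{n-1},\dots,\cH_{k_0}$ and use \eqref{eq:density}. Since the density of $X_{k_0}$ is at most $C\sigma_{k_0}^{-D}$, this gives
\[\E[\one_{\Omega_{\mathbf w}}\Psi(X_{k_0},\dots,X_n)]\le C\sigma_{k_0}^{-D}\prod_{k=k_0}^{n-1}b_k(w_k)\int\Psi(u)\,du_{k_0}\cdots du_n.\]
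Take $u_{k_0}$ and $\xi_k=u_{k+1}-g_k(u_k)$ as new variables; the Jacobian is $1$. For fixed $(\xi_k)$, the points $u_k$ form the orbit of $u_{k_0}$ under the maps $g_k+\xi_k$. By (c), and since $\|K\sigma_k\Theta_k\|\le1$, Lemma~\ref{lem:tube} bounds the integral over $u_{k_0}$, uniformly in $(\xi_k)$. Each remaining integral contributes
\[b_k(w_k)\int\frac{2^{D+1}\,d\xi}{(1+|\xi|_{k,w_k})^{D+1}}=C.\]
Summing over $\Theta$ and enlarging $C_r$ proves \eqref{eq:key}.

\emph{Step 3: coding the itineraries.} From now on we work on $\{\sup_n|y_n|\le R\}$. Let $\mathcal A$ be the finite set of cubes which meet $B_R$. Let $j\ge1$, and let $Q$ be a function on $\mathcal A^{j+1}$ with positive rational values, whose sum over the last coordinate is $1$. The weights $Q_n(\mathbf w)=\prod_{k=k_0}^{n-j}Q(w_k,\dots,w_{k+j})$ sum to $|\mathcal A|^j$ over the words $\mathbf w$ in $\mathcal A$. By \eqref{eq:key}, Markov's inequality and the Borel--Cantelli lemma, almost surely,
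\[Q_n(a_{k_0},\dots,a_n)\,T_n\le n^2B^n\qquad\text{for all large }n.\]
This holds simultaneously for the countably many choices of $j$ and $Q$. In addition, Lemma~\ref{lem:window}.i) and the strong law show that, almost surely,
\begin{equation}\label{eq:cesaro}
\frac1n\sum_{k<n}\min\Big(1,\ |x_{k+1}-f(x_k)|+\int_0^L|Y_{kL+s}-\phi_s(x_k)|\,ds\Big)\longrightarrow0.
\end{equation}

\emph{Step 4: passing to the limit.} Fix an outcome for which \eqref{eq:weights} and the conclusions of Step 3 hold. Let $\nu_{t_i}\to\nu$ and $n_i=\lfloor t_i/L\rfloor$. After extracting a subsequence, $\chi_{t_i}$ converges to its upper limit $\chi$, and the measures
\[\frac1{n_i}\sum_{k<n_i}\delta_{(x_k;\,a_k,a_{k+1},\dots)}\]
converge to a probability measure $\hat\nu$ on $B_R\times\mathcal A^{\mathbb N}$. Let $\nu'$ be its first marginal. By \eqref{eq:cesaro}, $\hat\nu$ is invariant under the product of $f$ and the shift, and $\nu=L^{-1}\int_0^L(\phi_s)_*\nu'\,ds$. In particular, $\nu$ is invariant under the flow. The measures $(\phi_s)_*\nu'$ all have the same entropy for $f$, and entropy commutes with averages of invariant measures. Hence $h_{\nu'}(f)=h_\nu(f)=Lh(\nu)$.

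Since $\log\|J_{t_i}\|_\wedge\le\log\|A_{n_i-1}\cdots A_{k_0}\|_\wedge+O(1)$, Step 3 and \eqref{eq:weights} give
\[L\chi\le\log B+C-\int\log Q(w_0,\dots,w_j)\,d\hat\nu(x;w_0,w_1,\dots).\]
The infimum of the last term over $Q$ is the conditional entropy of $w_j$ given $w_0,\dots,w_{j-1}$. As $j\to\infty$, it decreases to the entropy rate of the stationary sequence $(w_j)$.

Under $\hat\nu$, the point $x$ lies in the closure of the cube $w_0$, so by invariance $f^j(x)$ lies in the closure of $w_j$. Given the cube containing $f^j(x)$, there are thus at most $3^D$ possibilities for $w_j$. The entropy rate is therefore at most $h_{\nu'}(f)+D\log3$. Recalling the values of $B$ and $M$, we arrive at
\[\chi\le h(\nu)+\frac Dr\|DF\|_\infty+\frac{C_r}L.\]
Almost surely this holds for all $r$ and $L$. Let $L\to\infty$, and then $r\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dominated}]
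Only the first inequality remains to be proved, and we may assume that $G$ is not trivial. Extend $E$, $G$ and $\psi_G$ continuously to a neighborhood of $\Lambda$. For $b>0$, let $\cC_b(x)$ be the set of graphs of linear maps $G_x\to E_x$ of norm at most $b$. If $L$ is large, domination gives $Df(x)\cC_b(x)\subseteq\cC_{b/2}(f(x))$ for $x\in\Lambda$. By compactness, for each $b$ there is $\delta>0$ such that
\begin{equation}\label{eq:cone}
A\,\cC_b(x)\subseteq\cC_b(x')\quad\text{whenever}\quad d(x,\Lambda),\ |x'-f(x)|,\ \|A-Df(x)\|\le\delta.
\end{equation}
Given $\varepsilon>0$, we can take $b$ and then $\delta$ so small that, under the same conditions,
\[\log|\det(A|_H)|\ge\int_0^L\psi_G(\phi_s(x))\,ds-\varepsilon\qquad\text{for all }H\in\cC_b(x).\]
On $\Omega_\Lambda$, \eqref{eq:APT} shows that $(x_k,x_{k+1},A_k)$ satisfies these conditions for all $k$ beyond some $k_0$. Following the images of $G_{x_{k_0}}$ under the matrices $A_k$, we get
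\[\log\|A_{n-1}\cdots A_{k_0}\|_\wedge\ge\int_{k_0L}^{nL}\psi_G(Y_s)\,ds-\varepsilon n-o(n).\]
Hence $\liminf_i\chi_{t_i}\ge\nu(\psi_G)-\varepsilon/L$, and $\varepsilon$ is arbitrary.
\end{proof}

We turn to convergence in law. A constant loss on each window is no longer affordable, so we use a coupling. Let $\Lambda$ be a mixing hyperbolic attractor which is not an equilibrium. The next lemma involves deterministic maps only, and its proof is in Section~\ref{sec:appendix}.

\begin{lemma}[Spreading of a small Gaussian cloud]\label{lem:cloud}
There are an integer $L\ge2$ and an open neighborhood $O$ of $\Lambda$ with the following property. For every bounded Lipschitz $\varphi$, every $\varepsilon>0$ and every $b\ge1$, there are $s_0,\delta>0$ such that
\[\big|\E[\varphi(\phi_s\circ g_N\circ\dots\circ g_1(X))]-\pi_\Lambda(\varphi)\big|\le\varepsilon\]
whenever $s\ge s_0$, $\|g_j-f\|_{\sC^2}\le\delta$ for all $j$, and $X$ is Gaussian with mean in $f(O)$ and covariance between $b^{-1}\sigma^2I$ and $b\sigma^2I$, where $2^{-N/2}\le\sigma\le\delta$.
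\end{lemma}

\begin{proposition}[Loss of memory in logarithmic time]\label{prop:relax}
Let $L$ and $O$ be as in Lemma~\ref{lem:cloud}. For every bounded Lipschitz $\varphi$ and $\varepsilon>0$, there are $s_0,\sigma_*>0$, which depend on the steps only through $M_0$, such that the following holds. If $\sigma_k\le\sigma_*$,
\[2\log_2(1/\sigma_k)\le N\le3\log_2(1/\sigma_k),\qquad s_0\le s\le s_0+L,\qquad t=(k+1+N)L+s,\]
then $|\E[\varphi(Y_t)|\cG_k]-\pi_\Lambda(\varphi)|\le2\varepsilon$ on $\{x_k\in O\}$.
\end{proposition}

\begin{proof}
Let $S_j$ be a mollification of $V_j^{1/2}$ at scale $\sigma_j^{1/4}$. By Lemma~\ref{lem:window}.iii),
\[c_LI\le S_j\le C_LI,\qquad\|S_j\|_{\sC^2}\le C_L\sigma_j^{-1/2},\qquad\|S_j-V_j^{1/2}\|_\infty\le C_L\sigma_j^{\alpha/4}.\]
Put $P_j(x)=\mathscr N(f(x),\sigma_j^2S_j(x)^2)$. The usual bound on the distance between two Gaussian laws, and Lemma~\ref{lem:window}.ii), give
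\begin{equation}\label{eq:two}
\|P_j(x)-P_j(x')\|_{TV}\le C_L\frac{|x-x'|}{\sigma_j},\qquad W_1\big(\mathrm{Law}(x_{j+1}|\cG_j),P_j(x_j)\big)\le C_L\sigma_j^{1+\alpha/4}.
\end{equation}
By convexity of $W_1$, the second bound persists if we condition only on $\cG_k$ and $x_k,\dots,x_j$.

We work conditionally on $\cG_k$, and couple $(x_j)_{j\ge k}$ with the Markov chain $(X_j)_{j\ge k}$ which starts from $x_k$ and has kernels $P_j$. Suppose that both are built up to time $j$. Draw $x_{j+1}$ from its conditional law given $x_k,\dots,x_j$. Couple it optimally for $W_1$ with a point $X'$ of law $P_j(x_j)$. Then couple $X'$ maximally with a point $X_{j+1}$ of law $P_j(X_j)$. These couplings can be chosen measurably \cite[Corollary~5.22]{Vil09}, and both sequences have the required laws.

If $|x_j-X_j|\le\sigma_j^{1+\alpha/8}$, then \eqref{eq:two} and Markov's inequality show that $X_{j+1}=X'$ and $|x_{j+1}-X'|\le\sigma_{j+1}^{1+\alpha/8}$, except with probability $C_L\sigma_j^{\alpha/8}$. The error thus does not accumulate. With $n=k+1+N$,
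\begin{equation}\label{eq:coupled}
\prob(|x_n-X_n|>\sigma_k\,|\,\cG_k)\le C_L(N+1)\sigma_k^{\alpha/8}.
\end{equation}

Now $X_{j+1}=f(X_j)+\sigma_jS_j(X_j)\xi_j$ with independent standard Gaussian vectors $\xi_j$. Hence $X_n=g_N\circ\dots\circ g_1(X_{k+1})$, where the maps $g_i=f+\sigma_{k+i}S_{k+i}(\cdot)\xi_{k+i}$ are independent of the Gaussian vector $X_{k+1}$. Take $s_0$ and $\delta$ from Lemma~\ref{lem:cloud}, with $b$ given by the bounds on $S_k$. Since $\|g_i-f\|_{\sC^2}\le C_L\sigma_k^{1/2}|\xi_{k+i}|$, all these norms are at most $\delta$, except with probability $C_LN\sigma_k^{1/2}/\delta$. Applying the lemma conditionally on the maps, we find that, on $\{x_k\in O\}$,
\[|\E[\varphi(\phi_s(X_n))|\cG_k]-\pi_\Lambda(\varphi)|\le\varepsilon+o(1)\qquad\text{as }\sigma_k\to0.\]
By \eqref{eq:coupled}, replacing $X_n$ with $x_n$ costs $o(1)$. Finally, Lemma~\ref{lem:window}.i), applied on the boundedly many windows between $nL$ and $t$, gives $\E[|Y_t-\phi_s(x_n)|\,|\,\cG_k]\le C_{L,s_0}\sigma_k$.
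\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:law}]
The statement is trivial for a sink. Otherwise, it suffices to treat a bounded Lipschitz $\varphi$ with $\pi_\Lambda(\varphi)=0$. Fix $\varepsilon>0$, and take $s_0$ from Proposition~\ref{prop:relax}. For large $t$, let $n=\lfloor(t-s_0)/L\rfloor$, and let $k=k(t)$ be the largest integer with $k+1+2\log_2(1/\sigma_k)\le n$. Then $k\to\infty$, and $N=n-k-1$ satisfies
\[2\log_2(1/\sigma_k)\le N<1+2\log_2(1/\sigma_{k+1})\le3\log_2(1/\sigma_k).\]
Put $\zeta_k=\prob(\Omega'|\cG_k)\one_{\{x_k\in O\}}$. The proposition gives $|\E[\zeta_k\varphi(Y_t)]|\le2\varepsilon$. Since $\Omega'\subseteq\Omega_\Lambda$, martingale convergence shows that $\zeta_k\to\prob(\Omega'|\cF_\infty)$ in $L^1$. Hence $\limsup_t|\E[\varphi(Y_t)\one_{\Omega'}]|\le2\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ergodicity}]
The limit set is internally chain transitive, so it lies in some $\Lambda_I$. By Theorem~\ref{thm:dominated}, every limit point $\nu$ of $(\nu_t)$ satisfies $h(\nu)\ge\nu(\psi_{E^u})$. By Theorem~\ref{thm:BR}.i), $\Lambda_I$ is an attractor and $\nu=\pi_{\Lambda_I}$. Thus $\nu_t\to\pi_{\Lambda_I}$, and all the inequalities in Theorem~\ref{thm:dominated} are equalities. Since $\pi_{\Lambda_I}$ has full support, the limit set is the whole of $\Lambda_I$. This proves \emph{i)}. For \emph{ii)}, apply Theorem~\ref{thm:law} to each event $\{I=i\}$. The functional convergence then follows from \eqref{eq:APT}.
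\end{proof}

\section{Appendix}\label{sec:appendix}

\subsection{Appendix for the entropy inequality}

\begin{proof}[Proof of Lemma~\ref{lem:window}]
All expectations are conditional on $\cG_k$. Write $x=x_k$, $\sigma=\sigma_k$, $n_0=m(kL)$, $n_1=m((k+1)L)$ and $s_n=\tau_n-\tau_{n_0}$. Sums run over $n_0\le n<n_1$, and in them $\gamma_{n+1}\le\sigma^2$. Note that $|s_{m(kL+s)}-s|\le\sigma^2$ for $0\le s\le L$.

Let $z_n=\phi_{L-s_n}(y_n)$, so that $z_{n_0}=f(x)$ and $z_{n_1}=x_{k+1}+O(\sigma^2)$. Since $D\phi_t\,F=F\circ\phi_t$, Taylor's formula gives
\[z_{n+1}-z_n=\sigma\zeta_{n+1}+O_L\big(\gamma_{n+1}^2(1+|U_{n+1}|^2)\big),\qquad\zeta_{n+1}=\frac{\gamma_{n+1}}\sigma D\phi_{L-s_n}(y_n)U_{n+1}.\]
The remainders add up to at most $C_L\sigma^2$ in mean. The $\zeta_n$ are martingale increments with $\sum\E|\zeta_{n+1}|^2\le C_L$ and $\sum\E|\zeta_{n+1}|^3\le C_L\sigma$. Hence $\E|z_n-f(x)|\le C_L\sigma$, and therefore $\E|y_n-\phi_{s_n}(x)|\le C_L\sigma$. This is the first part of \emph{i)}. The second part follows from Grönwall's lemma, which gives
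\[\|A_k-Df(x)\|\le C_L\int_0^L|Y_{kL+s}-\phi_s(x)|\,ds.\]

The covariance of $\zeta_{n+1}$ given $\cF_n$ is $v_n(y_n)$, where
\[v_n(y)=\sigma^{-2}\gamma_{n+1}^2\,D\phi_{L-s_n}(y)\,\Sigma(y)\,D\phi_{L-s_n}(y)^\top.\]
Define $V_k(x)=\sum v_n(\phi_{s_n}(x))$. It is bounded and Hölder as claimed, and
\[\sum\E\|v_n(y_n)-v_n(\phi_{s_n}(x))\|\le C_L\sigma^\alpha.\]
Replace the $\zeta_{n+1}$, one at a time and starting with the last, by independent Gaussian vectors of covariances $v_n(\phi_{s_n}(x))$. A Taylor expansion of order three shows that $\E\varphi(\sum\zeta_{n+1})$ changes in total by at most $C_L(\sigma^\alpha\|D^2\varphi\|_\infty+\sigma\|D^3\varphi\|_\infty)$. Mollifying a $1$-Lipschitz function at scale $e$, we see that the $W_1$-distance between the law of $\sum\zeta_{n+1}$ and $\mathscr N(0,V_k(x))$ is at most $C_L(e+\sigma^\alpha/e+\sigma/e^2)$. Take $e=\sigma^{\alpha/3}$. Since $\E|Z_k-\sum\zeta_{n+1}|\le C_L\sigma$, we obtain \emph{ii)}.

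For the lower bounds, note that $D\phi_{L-s}(\phi_s(x))=Df(x)D\phi_s(x)^{-1}$. Keep first only the terms with $s_n<1$. For them, \eqref{eq:steps} gives $\gamma_{n+1}\ge e^{-M_0}\sigma^2$. Thus $V_k(x)\ge e^{-M_0}Df(x)\,\widetilde\Gamma\,Df(x)^\top$, where $\widetilde\Gamma$ is a Riemann sum for $\Gamma_1(x)$ of mesh at most $\sigma^2$. For small $\sigma$, this sum is at least $\frac12\Gamma_1(x)\ge cI$. Keep next only the terms with $s_n\ge L-1$, for which $\gamma_{n+1}\ge\sigma_{k+1}^2$. With $x'=\phi_{L-1}(x)$, the same argument gives
\[V_k(x)\ge\tfrac12(\sigma_{k+1}/\sigma)^2D\phi_1(x')\,\Gamma_1(x')\,D\phi_1(x')^\top\ge c(\sigma_{k+1}/\sigma)^2I.\]
Each bound involves the flow over one unit of time only, so $c$ does not depend on $L$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tube}]
We use the reparametrization lemma of Yomdin and Gromov (\cite[Section~3]{Gro87}; see also \cite{Yom87,Bur08}), in the following form. \emph{If $1\le j\le D$, $u:[0,1]^j\to\R^D$ is $\sC^r$ and $B$ is a ball of radius $1$, then $u^{-1}(B)$ is covered by the images of at most $C_r(1+\|D^ru\|_\infty)^{j/r}$ maps $\theta:[0,1]^j\to[0,1]^j$ of class $\sC^r$ such that $\|D^i(u\circ\theta)\|_\infty\le1$ for $1\le i\le r$.}

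After a dilation we may assume that $\rho=1$; undoing it multiplies the integral by $\rho^D\le1$. Let $\mathcal T$ be the tube in the statement. Let $u_0$ parametrize isometrically a unit cube parallel to a coordinate $j$-plane. If the derivatives of a map $u$ of orders $1$ to $r$ are bounded by $1$, then $\|D^r(g_k\circ u)\|_\infty\le C_rM$ by the chain rule. Applying the lemma $n$ times, we cover $u_0^{-1}(\mathcal T)$ by the images of at most $(C_rM^{j/r})^n$ maps $\theta$ with $\|D(g^n\circ u_0\circ\theta)\|_\infty\le1$. The area formula then gives
\[\int_{u_0^{-1}(\mathcal T)}\|\wedge^jD(g^n\circ u_0)\|\le\sum_\theta\int_{[0,1]^j}\|\wedge^jD(g^n\circ u_0\circ\theta)\|\le(C_rM^{j/r})^n.\]
The norm $\|\wedge^jDg^n\|$ is at most the sum, over the coordinate $j$-planes, of the Jacobians of $g^n$ along these planes. The tube lies in a ball of radius $1$. We conclude by Fubini's theorem and by summing over $0\le j\le D$, the case $j=0$ being trivial.
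\end{proof}

\subsection{Appendix for the convergence in law}

We use the absolute continuity theorem \cite[Section~8.6]{BP07}, in the following form. A neighborhood of $\Lambda$ is foliated by strong stable manifolds $W^{ss}(x)$, which are uniformly contracted and have continuous tangent spaces. Let $P$ be a compact $\sC^1$ disc, transverse to this foliation and of complementary dimension. If a disc $P'$ tends to $P$ in the $\sC^1$ topology, then the holonomy from $P'$ to $P$ is defined outside a vanishing neighborhood of the boundary, moves points by $o(1)$, and is absolutely continuous with Jacobian $1+o(1)$.

Suppose in addition that $P'$ and $P$ carry measures $\ell'$ and $\ell$ with continuous densities, and that the density of $\ell'$ tends uniformly to that of $\ell$ in the parametrizations. The holonomy then maps $\ell'$ to a measure which tends to $\ell$ in total variation. Consequently, for bounded Lipschitz $\varphi$,
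\begin{equation}\label{eq:holonomy}
\sup_{t\ge0}|\ell'(\varphi\circ\phi_t)-\ell(\varphi\circ\phi_t)|\longrightarrow0.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:cloud}]
We may assume that $\pi_\Lambda(\varphi)=0$. Near $\Lambda$, put $E_x=\R F(x)\oplus T_xW^{ss}(x)$, and let $G$ be a continuous extension of $E^u$. We use the cones $\cC_b$ from the proof of Theorem~\ref{thm:dominated}.

\emph{Step 1: curvature and distortion.} Let $C_0$ bound the norm of the projection onto $E_x$ along $H$, for $x$ near $\Lambda$ and $H\in\cC_1(x)$. On $\Lambda$, $\|D\phi_t|_E\|$ is bounded for $t\ge0$, while $G$ is expanded exponentially. In view of \eqref{eq:cone}, we can fix $L$ and then $\delta_0>0$ with the following property. If $\|g-f\|_{\sC^2}\le\delta_0$, then $g$ is a diffeomorphism and, for $d(x,\Lambda)\le\delta_0$ and $v\in H\in\cC_1(x)$,
\begin{equation}\label{eq:expand}
Dg(x)H\in\cC_1(g(x)),\qquad|Dg(x)v|\ge\max\big(2,\,C_0\|Dg(x)|_{E_x}\|\big)\,|v|.
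\end{equation}

Let $W$ be an embedded $\sC^2$ disc within distance $\delta_0$ of $\Lambda$, with tangent spaces in $\cC_1$. The second fundamental forms of $W$ and $g(W)$ are related by
\[\II_{g(W)}(Dg\,v,Dg\,v)=\Pi^\perp\big(D^2g(v,v)+Dg\,\II_W(v,v)\big),\]
where $\Pi^\perp$ is the projection onto the normal space of $g(W)$. Decompose $\II_W(v,v)$ along $E_x\oplus T_xW$. The second component is annihilated by $\Pi^\perp Dg$. Hence \eqref{eq:expand} gives
\[\|\II_{g(W)}\|_\infty\le\tfrac14\|D^2g\|_\infty+\tfrac12\|\II_W\|_\infty.\]
As long as they stay near $\Lambda$, the successive images of a flat disc therefore have curvature at most a constant $C_1$. On such a disc, $x\mapsto\log|\det(Dg(x)|_{T_xW})|$ is Lipschitz for the intrinsic distance, with a uniform constant $C_2$. If a measure on the disc has a density whose logarithm is $\lambda$-Lipschitz, its image under $g$ has the same property with the constant $(\lambda+C_2)/2$.

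\emph{Step 2: plaques.} Fix $\rho>0$ small. Cover $\Lambda$ by finitely many boxes
\[R_i=\{z_i+v+e:\ v\in G_{z_i},\ e\in E_{z_i},\ |v|<\rho,\ |e|<\rho\},\qquad z_i\in\Lambda,\quad1\le i\le i_0.\]
A \emph{plaque of index $i$} is a disc $\{z_i+v+w(v):v\in G_{z_i},\,|v|\le2\rho\}$, where $w$ is a $\sC^2$ map to $E_{z_i}$ with $|w|\le7\rho$, $\|Dw\|\le2$ and $\|D^2w\|\le C_3$.

For small $\rho$, we have $\cC_1(x)\subseteq\cC_2(z_i)$ whenever $|x-z_i|\le10\rho$, and plaques are uniformly transverse to $E$. Let $W$ be a disc as in Step 1, of curvature at most $C_1$. Near $z_i$ it is locally a graph over $G_{z_i}$ of slope at most $2$, and we choose $C_3$ to bound the second derivative of such graphs. By continuation of these graphs, each point of $W\cap R_i$ at intrinsic distance at least $1$ from $\partial W$ lies on a plaque of index $i$ contained in the interior of $W$. Two such plaques are equal or disjoint, because the set where their defining maps agree is open and closed.

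Choose continuous functions $\beta_i:\R^D\to[0,1]$, supported in $R_i$, whose sum is $1$ on a neighborhood $O'$ of $\Lambda$. We take $O'$ within distance $\delta_0$ of $\Lambda$. Since $\Lambda$ is an attractor, there are an open neighborhood $O$ of $\Lambda$ and $\delta_1>0$ such that every $\delta_1$-pseudo-orbit of $f$ which starts in $O$ stays in $O'$. This defines $O$.

\emph{Step 3: plaques equidistribute uniformly.} Let $\epsilon(s)$ be the supremum of $|\ell(\beta_i\cdot\varphi\circ\phi_t)|$ over all $t\ge s$, all $i$, and all probability measures $\ell$ on plaques of index $i$ whose density has a $(C_2+1)$-Lipschitz logarithm. We claim that $\epsilon(s)\to0$.

Take a sequence of such measures $\ell_n$, on plaques $P_n$ of the same index $i$, and times $t_n\to\infty$. By the Arzelà--Ascoli theorem, we may assume that $P_n$ converges in $\sC^1$ to a disc $P$, and that the densities converge uniformly to the density of a measure $\ell$. For small $e>0$, put
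\[\tilde\ell_n=\frac1e\int_0^e(\phi_s)_*(\beta_i\ell_n)\,ds,\qquad\tilde\ell=\frac1e\int_0^e(\phi_s)_*(\beta_i\ell)\,ds.\]
Since $\varphi$ is Lipschitz and $F$ is bounded, $|\tilde\ell_n(\varphi\circ\phi_t)-\ell_n(\beta_i\cdot\varphi\circ\phi_t)|\le C_\varphi e$ for all $t$. The new measures have continuous densities on the discs swept out by $P_n$ and $P$ under the flow. These discs are transverse to the strong stable foliation and have complementary dimension. By \eqref{eq:holonomy},
\[\tilde\ell_n(\varphi\circ\phi_{t_n})-\tilde\ell(\varphi\circ\phi_{t_n})\to0.\]
Now let $\hat\ell$ be the average of the translates of $\tilde\ell$ by the vectors of a small ball of $\R^D$. By \eqref{eq:holonomy} again, $\sup_t|\hat\ell(\varphi\circ\phi_t)-\tilde\ell(\varphi\circ\phi_t)|\le e$ if the ball is small enough. The measure $\hat\ell$ is absolutely continuous, so $\hat\ell(\varphi\circ\phi_t)\to0$ by Theorem~\ref{thm:BR}.ii). Altogether, $\limsup_n|\ell_n(\beta_i\cdot\varphi\circ\phi_{t_n})|\le(C_\varphi+1)e$. As $e$ is arbitrary, the claim follows.

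\emph{Step 4: conclusion.} Let $z\in f(O)$ be the mean of $X$, and write $X=z+v+v'$ with $v\in G_z$ and $v'\perp G_z$. Condition on $|v|\le\sqrt\sigma$ and $|v'|\le\sqrt\sigma$, an event of probability $1-o(1)$ as $\sigma\to0$, and then on the value of $v'$. We obtain a probability measure on a flat disc of radius $\sqrt\sigma$. For small $\sigma$ this disc is tangent to $\cC_1$, and the logarithm of the density is Lipschitz with constant $C_b\sigma^{-3/2}$.

If $\delta$ is small, all the images of this disc under $g_1,\dots,g_N$ stay in $O'$. Let $W$ be the last image and $\mu$ the image measure. By Step 1, $W$ has curvature at most $C_1$. The logarithm of the density of $\mu$ is Lipschitz with constant at most $2^{-N}C_b\sigma^{-3/2}+C_2\le C_2+1$, because $2^{-N}\le\sigma^2$. By \eqref{eq:expand}, the points with $|v|\le\sqrt\sigma/2$ are sent at intrinsic distance at least $2^N\sqrt\sigma/2\ge1$ from $\partial W$.

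For each $i$, split $\beta_i\mu$ over the disjoint plaques of index $i$ contained in the interior of $W$. Steps 2 and 3 give
\[|\mu(\varphi\circ\phi_s)|\le i_0\,\epsilon(s)+\|\varphi\|_\infty\,\mu\{x\in W:d_W(x,\partial W)<1\}.\]
After averaging over $v'$, the last term is $o(1)$, since $\prob(|v|>\sqrt\sigma/2)\to0$. It remains to choose $s_0$ with $i_0\,\epsilon(s_0)\le\varepsilon/2$, and then $\delta$ small.
\end{proof}

\end{document}
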